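# The adjacent vertex distinguishing total coloring conjecture holds for large maximum degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of sufficiently large maximum degree $\Delta$ has a total coloring with $\Delta+3$ colors in which adjacent vertices see different sets of colors. This confirms the AVD Total Coloring Conjecture of Zhang, Chen, Li, Yao, Lu and Wang for large $\Delta$, and the bound is sharp. In particular, the total chromatic number of such a graph is at most $\Delta+3$. This improves the bound $\Delta+10^{26}$ of Molloy and Reed and is within one color of the Total Coloring Conjecture.

## 1. Introduction

Graphs are finite and simple. A *total coloring* colors the vertices and edges so that adjacent or incident elements get different colors. The *color set* of a vertex consists of its own color and the colors of its edges. A total coloring is *adjacent vertex distinguishing* (AVD) if adjacent vertices have different color sets. Let $\chi''(G)$ and $\chi''_a(G)$ be the least numbers of colors in a total coloring and in an AVD total coloring.

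Zhang et al. [22] conjectured that $\chi''_a(G)\le\Delta+3$ for every graph of maximum degree $\Delta$. Complete graphs of odd order at least three attain this bound. The conjecture was known for special classes, including graphs with $\Delta\le4$ (see [15]), 2-degenerate graphs [16] and, by recent work of Behera, Francis and Pallathumadam [3], 3-degenerate graphs. For general graphs, Coker and Johannson [6] proved $\chi''_a(G)\le\chi''(G)+O(1)$.

As they observed, the conjecture requires a large improvement in the known bounds on $\chi''$ itself. The Total Coloring Conjecture of Behzad [4] and Vizing [21] asserts that $\chi''(G)\le\Delta+2$. Chen, Folz and Shan [5] recently proved it for large $n$-vertex graphs with $\Delta\ge(n-1)/2$. The best published general bound has been $\chi''(G)\le\Delta+10^{26}$ for large $\Delta$, proved by Molloy and Reed [17] in 1998.

**Theorem 1.** *There is $\Delta_0$ such that every graph $G$ of maximum degree $\Delta\ge\Delta_0$ satisfies $\chi''_a(G)\le\Delta+3$.*

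**Corollary 2.** *Every graph $G$ of maximum degree $\Delta\ge\Delta_0$ satisfies $\chi''(G)\le\Delta+3$.*

There is no restriction on the order or structure of $G$. We do not compute $\Delta_0$, and we do not settle smaller degrees or the Total Coloring Conjecture itself.

**Outline.** Set aside the edges inside the almost-cliques of $G$, and color the other edges with $\Delta+1$ colors by Vizing's theorem. Two colors $\infty_1,\infty_2$ remain. A vertex can take the color of one of its edges if that edge is recolored $\infty_1$ or $\infty_2$. Doing this at every vertex would use up two perfect matchings and leave no room for error.

We create room by using random Kempe changes to spread out the colors missing at the vertices. A small proportion of the vertices can then take one of their own missing colors at no cost. A nibble colors almost all other vertices, and the saved capacity handles the rest. The same spreading property lets us distinguish neighbors. Finally, we complete the almost-cliques using a decomposition theorem of Keevash.

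The sparse–dense decomposition is a variant of Reed's [20]. Recoloring the edges that conflict with a vertex coloring, and exploiting repeated colors in sparse neighborhoods, are ideas found in [17, 18]. Distinguishing neighbors by recoloring a few random edges is due to Hatami [11]. Kempe changes are used to balance color sets in [2], and to coordinate missing colors in [1].

## 2. Conventions and tools

Put $q=\Delta+1$ and $L=\log q$, and assume that $q$ is large. Fix a sufficiently small absolute constant $\tau>0$, and put
$$k=L^{13},\qquad \eta=L^{-14},\qquad \varepsilon=\eta^3,\qquad \sigma=\eta^5,\qquad \gamma=\sigma^{100}.$$
Let $C$ be a set of $q$ colors and let $C^*=C\cup\{\infty_1,\infty_2\}$. Fix a partition $C=C_0\cup C_1$ with $|C_0|=\lceil\sigma^4q\rceil$.

We write $X+a$ and $X-a$ for adding and removing an element, and $\omega(X)=\sum_{x\in X}\omega(x)$. The notation $\tilde O$ hides a bounded power of $L$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(q^{-c})$ for every fixed $c$. A family of functions is *local* if every support has size $q^{O(1)}$ and every point lies in $q^{O(1)}$ supports.

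We use the Lovász Local Lemma in the following form. Suppose that each of a family of events holds w.o.p. and depends on $q^{O(1)}$ of a set of independent variables, and that each variable affects $q^{O(1)}$ events. Then the events can all hold simultaneously.

Finner's inequality [8] states that
$$\mathbb E\prod_i Y_i^{\alpha_i}\le\prod_i(\mathbb EY_i)^{\alpha_i}$$
for nonnegative functions $Y_i$ of independent variables, provided that $\alpha_i\ge0$ and, for each variable, the exponents of the functions depending on it sum to at most 1. It gives a weighted form of the read-$k$ bound of [9].

**Lemma 3.** *Let $X=\sum X_i$, where the $X_i\in[0,c_i]$ are functions of independent variables and $\sum c_i=\tilde O(1)$. Suppose that, for each variable, the sum of $c_i$ over the terms depending on it is at most $\beta=\tilde O(1/q)$. Then w.o.p. $|X-\mathbb EX|\le q^{-1/3}$.*

*Proof.* Finner's inequality with exponents $c_i/\beta$, followed by Hoeffding's lemma, gives $\mathbb Ee^{\theta(X-\mathbb EX)}\le\exp(\theta^2\beta\sum c_i/8)$ for all real $\theta$. So a deviation of $t$ has probability at most $2\exp(-2t^2/(\beta\sum c_i))$. ∎

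**Lemma 4.** *Let $\sqrt q\le\ell\le q$ be an integer. Let a graph of maximum degree at most $\ell/10$ have its vertices partitioned into parts of size at least $\ell$. Fix a local family of $[0,1]$-valued vertex weightings, each of total weight at most $\ell$. Then there is an independent set with one vertex in each part that has weight at most $2L^2$ in every weighting.*

*Proof.* Shrink the parts to size $\ell$ and keep each vertex independently with probability $L^2/\ell$. By Chernoff's bound and the Local Lemma, we can ensure that each part keeps at least $L^2/2$ vertices, each vertex has at most $L^2/4$ kept neighbors, and each kept weight is at most $2L^2$. Haxell's theorem [12] gives an independent transversal whenever all parts have size at least twice the maximum degree. ∎

The next result is the case $H=K_3$, $\mathcal P=(\{1,2\},\{3\})$ of [13, Theorem 3.2], which is a case of [14, Theorem 7.8]. The bounds on non-neighbors give the typicality required there, and the degree conditions give divisibility.

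**Theorem 5 (Keevash).** *There is $\tau_0>0$ such that the following holds for large $q$. Let $J$ be a graph on $Q\sqcup P$, where $q/2\le|Q|,|P|\le2q$ and $P$ is independent. Suppose that:*

- *each vertex of $Q$ has at most $\tau_0q$ non-neighbors, and has equally many neighbors in $Q$ and in $P$;*
- *each vertex of $P$ has at most $\tau_0q$ non-neighbors in $Q$, and has even degree.*

*Then $E(J)$ decomposes into triangles, each with two vertices in $Q$ and one in $P$.*

## 3. Clusters

Fix a graph $G$ of maximum degree $\Delta$ on a vertex set $V$, and let $\rho=\varepsilon\tau/4$.

**Lemma 6.** *There is a partition of $V$ into a set $S$ and sets called clusters such that, for every cluster $Q$:*

- **(Q1)** $\big||Q|-\Delta\big|\le\varepsilon\Delta$, *and at most $\varepsilon\Delta^2$ edges leave $Q$;*
- **(Q2)** *each vertex of $Q$ has at least $(1-2\tau)\Delta$ neighbors in $Q$, and each other vertex has at most $(1-\tau/2)\Delta$ neighbors in $Q$.*

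*Moreover, the neighborhood of each vertex of $S$ spans fewer than $(1-\rho)\Delta^2/2$ edges.*

*Proof.* Call $v$ dense if $N(v)$ spans at least $(1-\rho)\Delta^2/2$ edges. In that case $d(v)\ge(1-\rho)\Delta$ and
$$\sum_{u\in N(v)}\big(\Delta-|N(u)\cap N(v)|\big)\le\rho\Delta^2.\tag{1}$$
In particular, at most $\rho\Delta^2$ edges leave $N(v)$. Let $Q(v)=\{u:|N(u)\cap N(v)|\ge(1-\tau)\Delta\}$. Then
$$|Q(v)\triangle N(v)|\le\rho\Delta/\tau+\rho\Delta/(1-\tau)\le\varepsilon\Delta/2,$$
so $Q(v)$ satisfies (Q1) and (Q2). Take a maximal disjoint family of these sets as the clusters.

It remains to show that every dense vertex $v'$ lies in a cluster. The set $Q(v')$ meets some cluster $Q(v)$, so $v$ and $v'$ have at least $(1-2\tau)\Delta$ common neighbors. By (1), all but $\varepsilon\Delta$ of these have at least $(1-\tau/2)\Delta$ neighbors in each of $N(v)$ and $N(v')$. Any one such vertex shows that $|N(v)\cap N(v')|\ge(1-\tau)\Delta$. Hence $v'\in Q(v)$. ∎

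Let $G_0$ be $G$ with the edges inside clusters deleted, and let
$$W=\{v\in S:d_G(v)>\Delta/2\}.$$
A vertex of $W$ is *heavy for* a cluster $Q$ if it has at least $\eta\Delta$ neighbors in $Q$. Define a graph $F$ on $V$ by taking the edges of $G[W]$ and joining any two vertices that are heavy for the same cluster. Vertices outside $W$ are isolated in $F$.

**Lemma 7.** *$F$ has maximum degree at most $\Delta$, and each neighborhood in $F$ spans at most $(1/2-3\sigma)\Delta^2$ edges of $F$.*

*Proof.* At most $\eta^2\Delta$ vertices are heavy for a given cluster. So a vertex that is heavy for $j\ge1$ clusters has $F$-degree at most $(1-j\eta+j\eta^2)\Delta\le(1-\eta/2)\Delta$. This gives both claims for heavy vertices.

Let $v\in W$ be heavy for no cluster, so that $N_F(v)\subseteq N_G(v)$. If $v$ has at least $\rho\Delta$ heavy neighbors, summing degrees shows that $N_F(v)$ spans at most $(1-\rho\eta/2)\Delta^2/2$ edges. Otherwise it spans at most $(1-\rho+\rho^2)\Delta^2/2$ edges. Both bounds suffice. ∎

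For a cluster $Q$, put $\omega_Q(v)=|N_G(v)\cap Q|/(\eta\Delta)$ if $v\in W$ is not heavy for $Q$, and $\omega_Q(v)=0$ otherwise. Let $\Omega$ consist of the functions $\omega_Q$ and the indicator functions of all clusters, all neighborhoods in $G_0$ and all neighborhoods in $F$. This is a local family of functions $V\to[0,1]$, each of total weight at most $2q$.

## 4. Spreading the missing colors

Given a proper edge coloring of $G_0$ with colors in $C$, let $B(v)\ne\emptyset$ be the set of colors of $C$ missing at $v$.

**Lemma 8.** *There are a proper edge coloring $\varphi:E(G_0)\to C$ and colors $m(v)\in B(v)$ such that:*

- **(K1)** $\omega(\{v:m(v)=a\})\le k$ *for all $\omega\in\Omega$ and $a\in C$;*
- **(K2)** $\omega(\{v\in W:|B(v)\triangle Y|\le2\})\le k$ *for all $\omega\in\Omega$ and all $Y\subseteq C$ with $|Y|\ge2$;*
- **(K3)** *each color appears at no more than $\eta q$ vertices of any cluster;*
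- **(K4)** *each $v\in W$ has at least $|C_0|/3$ edges with colors in $C_0$.*

*Proof.* For a matching $M$ on $C$, let $\pi_M$ transpose each pair of $M$ independently with probability $1/2$. We first find matchings $M_1,\dots,M_r$, with $2\le r=O(L^5)$, such that $\pi_{M_r}\cdots\pi_{M_1}$ is within total variation distance $2/q$ of uniform.

A step of the Thorp shuffle is $\pi_M$, for a perfect matching $M$, followed by a fixed permutation. Morris [19] proved that its mixing time on any even number $n$ of cards is $O(\log^4n)$. Hence $O(\log^5n)$ steps give distance at most $n^{-2}$. Moving the fixed permutations to the end only changes the matchings, which settles even $q$. For odd $q$, fix colors $a\ne b$, and shuffle first $C-a$ and then $C-b$. If these two shuffles were exactly uniform, their product would be uniform on $\{\pi:\pi(a)\ne b\}$. That distribution is at distance $1/q$ from uniform, which settles odd $q$.

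Start with any coloring given by Vizing's theorem and any choice of $m$. In round $t$, consider each pair $\{a,b\}\in M_t$ and each component, including isolated vertices, of the spanning subgraph formed by the edges colored $a$ or $b$. Independently with probability $1/2$, interchange $a$ and $b$ on the edges of the component and in the values $m(v)$ at its vertices.

The *state* $z(v)=(B(v),m(v))$ of any one vertex then moves according to $\pi_{M_t}$. Each coin affects the states of at most two vertices, namely the ends of its path.

We track the indicator functions $g$ of the following properties of a state $(B,m)$, for all colors $a$ and all sets $Y$ with $|Y|\ge2$:

1. $m=a$;
2. $|B|\le q/2+1$ and $|B\triangle Y|\le2$;
3. $a\notin B$.

Let $z_t(v)$ be the state after round $t$. For $\omega\in\Omega$, put
$$g_t(z)=\mathbb E\,g(\pi_{M_r}\cdots\pi_{M_{t+1}}z),\qquad X_t=\sum_v\omega(v)g_t(z_t(v)).$$
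Fix the outcome of the first $t-1$ rounds. Then $\mathbb EX_t=X_{t-1}$. With $\theta=1/r$, Finner's inequality with exponents $1/2$ gives
$$\mathbb Ee^{\theta X_t}\le\exp\big((e^{2\theta}-1)X_{t-1}/2\big)\le e^A,\qquad\text{where } A=\theta(1+2\theta)X_{t-1}.$$
Markov's inequality for $e^{\theta X_t}-1$ yields
$$\Pr\big(X_t>(1+2/r)X_{t-1}+rL^2\big)\le\frac{e^A-1}{e^{A+L^2}-1}\le\frac{X_{t-1}}{e^{L^2}-1}.$$
Each state has only $O(q^2)$ of the tracked properties. So, for fixed $\omega$, the sum of $X_{t-1}$ over all $g$ is $O(q^3)$. Hence w.o.p. $X_t\le(1+2/r)X_{t-1}+rL^2$ holds for all $g$ at once.

For $v\in W$, we also track
$$X'_t(v)=\sum_{c\in B_t(v)}\Pr(\pi_{M_r}\cdots\pi_{M_{t+1}}c\in C_0),$$
where $B_t(v)$ is the missing set after round $t$. The pairs of $M_t$ contribute independently to this sum, and its mean is $X'_{t-1}(v)$. So w.o.p. $X'_t(v)\le X'_{t-1}(v)+q^{2/3}$.

Apply the Local Lemma in each round. At the end, $X_r\le e^2X_0+O(L^{12})$ for all $\omega$ and $g$. It remains to estimate the initial values.

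For property 1 we have $X_0=O(1)$, which gives (K1). For property 2, consider the proportion of $|Y|$-element sets within distance 2 of a fixed nonempty set $B$ of size at most $q/2+1$. It is $O(q)/\binom q2$ if $|Y|=2$, it is $O(q^2)/\binom q3$ if $3\le|Y|\le q-3$, and it is zero otherwise. So again $X_0=O(1)$, which gives (K2). For property 3, with $\omega$ the indicator of a cluster, (Q1) gives $X_0\le\varepsilon q+4$ and hence (K3). Finally,
$$|B(v)\cap C_0|=X'_r(v)\le X'_0(v)+rq^{2/3}\le(1/2+o(1))|C_0|$$
for $v\in W$, which gives (K4). ∎

Fix $\varphi$, $B$ and $m$ from now on. By (K1) and (K2),
$$\omega(\{v\in W:B(v)=Y\})\le k\quad\text{for all }\omega\in\Omega\text{ and }Y\subseteq C.\tag{2}$$

## 5. A rounding lemma

For a graph with nonnegative vertex weights $y$, and a vertex $o$, put
$$\Lambda_y(o)=\sum_{u\in N(o)}y(u),\qquad\Theta_y(o)=\sum_{uu'\text{ an edge inside }N(o)}y(u)y(u').$$

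**Lemma 9.** *Suppose that $y(o)=\tilde O(1/q)$, $\Lambda_y(o)\le1+\sigma^3$ and $\Theta_y(o)\le1/2-\sigma$ for every vertex $o$. Then there is a random independent set $I$, generated by independent variables attached to the vertices, such that:*

- *$\Pr(o\in I)=y(o)$, and this event depends only on the variables within distance 2 of $o$;*
- *$I$ is contained in a set $I^+$ that contains each $o$ independently with probability at most $2Ly(o)$.*

*Proof.* Discard the vertices of weight zero. Give each $o$ an independent exponential clock of rate $y(o)$. Say that $o$ wins if its clock rings by time $L$ and before those of all its neighbors. With $\lambda=y(o)+\Lambda_y(o)$, this has probability
$$y(o)(1-e^{-L\lambda})/\lambda\ge(1-2\sigma^3)y(o),$$
because $(1-e^{-L\lambda})/\lambda$ is decreasing in $\lambda$. Thin the winners independently to get an independent set $I_1$ with $\Pr(o\in I_1)=(1-2\sigma^3)y(o)$.

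For nonadjacent $u,u'$, the events $u\in I_1$ and $u'\in I_1$ are nonnegatively correlated. Indeed, given the clocks of $u$ and $u'$, both winning events are increasing in all other clocks, so Harris's inequality applies.

Fix $o$, and let $X=|I_1\cap N(o)|$ and $\mu=\mathbb EX\le1$. We claim that
$$\Pr(X=0)=1-\mu+\mathbb E(X-1)^+\ge10\sigma^3.$$
This is clear if $\mu\le1-\sigma/2$. Otherwise,
$$\mathbb EX(X-1)\ge\mu^2-2\Theta_y(o)-\tilde O(1/q)\ge\sigma/2.$$
Also $\mathbb EX^3=O(L^3)$, since $X$ is at most the number of neighbors whose clocks ring by time $L$. By Cauchy–Schwarz, $\mathbb E(X-1)^+\ge(\sigma/2)^2/\mathbb EX^3\ge10\sigma^3$, proving the claim.

Now sample each $o$ independently with probability $y(o)$. Add a sampled vertex to $I_1$ if it has no sampled neighbor and its closed neighborhood misses $I_1$. The set remains independent, and $o$ is added with probability at least $y(o)\cdot\frac13\cdot9\sigma^3$. Every $o$ is now present with probability at least $y(o)$, and a final thinning gives $I$. Let $I^+$ consist of the vertices that were sampled or whose clocks rang by time $L$. ∎

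Consider a finite set of *slots* and a finite set of *options*. Each option has a color in $C$ and contains one or two slots. Assume that options of the same color share no slot, and that any two distinct slots lie together in at most one option. For each color $a$, let $F_a$ be a graph of maximum degree at most $3q$ on the options of color $a$.

**Lemma 10.** *Give the options nonnegative weights $x(o)=\tilde O(1/q)$. Suppose that $x(s):=\sum_{o\ni s}x(o)\le1$ for each slot $s$, and that $\Lambda_x\le1+\sigma^3/2$ and $\Theta_x\le1/2-2\sigma$ in every $F_a$. Fix a local family of functions $\omega$ from the slots to $[0,1]$, each of total weight at most $4q$, and write $\omega(o)=\sum_{s\in o}\omega(s)$.*

*Then there is a set $M$ of slot-disjoint options, whose part $M_a$ of each color $a$ is independent in $F_a$, such that for every $\omega$ in the family:*

- **(R1)** $\sum_{o\in M}\omega(o)\ge\sum_s\omega(s)x(s)-\gamma^2q$;
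- **(R2)** $\sum_{o\in M_a}\omega(o)\le L^2$ *whenever* $\sum_{o\text{ of color }a}\omega(o)x(o)\le3$.

*Proof.* Put $\delta=\gamma^3$ and $\xi=q^{-1/4}$. Multiply $x$ by $1-2\delta$, which costs at most $8\delta q$ in (R1). Partition $C$ into $r=\tilde O(1)$ blocks, small enough that the weight $x_i(s)$ of the options at $s$ with colors in block $i$ is always at most $\delta^2$. Put
$$p_i(s)=1-\sum_{j\le i}(x_j(s)+\xi)\ge\delta.$$
We process one block per round. Initially all slots are alive. Let $Z_i(s)=1/p_i(s)$ if $s$ is alive after round $i$, and $Z_i(s)=0$ otherwise. For a set $A$ of slots, let $Z_i(A)=\prod_{s\in A}Z_i(s)$.

We track the following sums:

- (a) $\sum_{o\ni s,\ o\text{ in block }j}x(o)Z_i(o-s)$, for each slot $s$ and block $j$;
- (b) $\Lambda(o)$ and $\Theta(o)$ for the weights $u\mapsto x(u)Z_i(u)$, for each option $o$;
- (c) $\sum_{o\text{ of color }a}\omega(o)x(o)Z_i(o)$, for each $\omega$ and $a$.

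Each has the form $\Phi_i=\sum_Ac_AZ_i(A)$ with $|A|\le4$ and $c_A\ge0$, where
$$\sum_Ac_A=\tilde O(1),\qquad\sum_{A\ni s}c_A=\tilde O(1/q)\quad\text{for every slot }s.\tag{3}$$
We will maintain $|\Phi_i-\Phi_{i-1}|\le2q^{-1/3}$, and hence $|\Phi_i-\Phi_0|\le\xi$.

*Round $i$.* Let $y(o)=x(o)Z_{i-1}(o)$. By (b), Lemma 9 applies in every $F_a$. Draw the resulting sets $I_a$ independently for the colors $a$ of block $i$. A slot is *hit* if it lies in an option of one of these sets. By (a), a live slot $s$ is hit with probability at most
$$(x_i(s)+\xi)/p_{i-1}(s)=1-p_i(s)/p_{i-1}(s).$$
Kill all hit slots. Kill further slots by independent coins, so that each live slot $s$ survives with probability exactly $p_i(s)/p_{i-1}(s)$. Go through the colors of the block in order, and add to $M$ each option of $I_a$ that has no slot hit by an earlier color.

*Expectations.* The set $I_a$ hits a given slot with probability $\tilde O(1/q)$. By comparison with $I_a^+$, it hits two given slots with probability $\tilde O(1/q^2)$, unless they form an option of color $a$. This exception occurs for at most one color. Thus, for $|A|\le4$,
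$$\sum_a\Big|\Pr(I_a\text{ misses }A)-\prod_{s\in A}\Pr(I_a\text{ misses }s)\Big|=\tilde O(1/q).$$
Since the colors and coins are independent, $\mathbb EZ_i(A)=Z_{i-1}(A)\pm\tilde O(1/q)$. By (3), $\mathbb E\Phi_i=\Phi_{i-1}\pm\tilde O(1/q)$.

*Concentration.* Changing the status of a slot $s$ changes $\Phi_i$ by at most $b(s)=\delta^{-4}\sum_{A\ni s}c_A$. By (3) and Chernoff's bound for $I_a^+$, there is $\beta=\tilde O(1/q)$ such that w.o.p. the slots hit by $I_a$ have total $b$-weight at most $\beta$.

For the analysis of $\Phi_i$, replace $I_a$ by $\emptyset$ whenever this bound fails. This leaves $\Phi_i$ unchanged w.o.p., and changes its mean by $o(1/q)$. Now apply McDiarmid's inequality to the truncated sets and the coins. The squares of the bounded differences sum to at most $4q\beta^2+\sum_sb(s)^2=\tilde O(1/q)$. So w.o.p. $|\Phi_i-\Phi_{i-1}|\le2q^{-1/3}$.

*The weight added to $M$.* By (c) and Chernoff's bound for $I_a^+$, w.o.p. $\sum_{o\in I_a}\omega(o)=\tilde O(1)$. Under the hypothesis of (R2), this sum is w.o.p. at most $L^2$.

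Given the earlier colors, the expected $\omega$-weight added by color $a$ is the sum of $\omega(o)y(o)$ over its options with no slot hit so far. These include every option whose slots all survive the round. Since $p_i(s)/p_{i-1}(s)\ge1-2\delta$, such an option has $y(o)\ge(1-4\delta)x(o)Z_i(o)$. Truncate the increments at $\tilde O(1)$ as above and apply Azuma's inequality. W.o.p. the $\omega$-weight added in the round is at least
$$(1-4\delta)\sum_{o\text{ in block }i}\omega(o)x(o)Z_i(o)-q^{2/3}.$$

All these events are local in the variables of Lemma 9 and the coins. The Local Lemma therefore lets us satisfy them in every round. Summing over the rounds and using (c), the total loss in (R1) is at most $24\delta q+\xi q+rq^{2/3}\le\gamma^2q$. ∎

## 6. Coloring outside the clusters

All edges of $G$ at a vertex of $W$ lie in $G_0$. So the next proposition determines the final color sets on $W$.

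**Proposition 11.** *There are a proper edge coloring $\psi:E(G_0)\to C^*$, obtained from $\varphi$ by recoloring some edges $\infty_1$ or $\infty_2$, and a proper coloring $f:W\to C$ of $F[W]$ such that:*

- **(P1)** *no edge at $v\in W$ has color $f(v)$, and vertices of $W$ that are adjacent in $G$ have different color sets;*
- **(P2)** $\omega(f^{-1}(a))\le2k$ *for all $\omega\in\Omega$ and $a\in C$;*
- **(P3)** *in each cluster, at most $4\tau q$ vertices meet a recolored edge.*

The proof occupies the rest of this section.

### 6.1. Random choices

Put $n=|C_1|$ and $p_v=\max\{\tau,|C_1\setminus B(v)|/n\}$. For $v\in W$, the second term is the larger. Make all of the following choices independently.

**Types.** Give each $v\in V$ a type $\mathsf O,\mathsf H,\mathsf R$ or $\mathsf D$, with respective probabilities
$$(1-2\gamma)p_v,\qquad\gamma p_v,\qquad\gamma p_v,\qquad1-p_v.$$
Type $\mathsf O$ is the ordinary type. Vertices of type $\mathsf H$ will take the color $m(v)$, those of type $\mathsf R$ form a reserve, and those of type $\mathsf D$ will take one of their many missing colors.

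**Sides.** Give each $v$ a uniform side $i(v)\in\{1,2\}$. The vertex has two slots. Slot $v^+$ stands for an edge of color $\infty_{i(v)}$ at $v$, and slot $v^-$ for an edge of color $\infty_{3-i(v)}$.

**Marks.** For $v\in W$ and $a\in C$, the *outcomes* of the pair $(v,a)$ are
$$B(v)-a\quad\text{if }a\in B(v),\qquad\qquad B(v)+a\ \text{ and }\ B(v)-m(v)+a\quad\text{if }a\notin B(v).$$
Two pairs $(u,a),(v,b)$ *clash* if $uv\in E(G[W])$ and they have a common outcome of size at least 2. A vertex and an outcome determine the color. So by (K2), each pair clashes with at most $2k$ others.

Sample each pair with probability $1/(4k)$. Call a pair *marked* if it is sampled and no pair clashing with it is sampled. Marked pairs never clash. Any one pair, or any two non-clashing pairs, are marked with probability at least $1/(64k^2)$.

This completes the random choices. For $v\in W$, the *blockers* of $(v,a)$ are:

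- the vertices $u\in N_F(v)$ with $m(u)=a$;
- if $a\notin B(v)$, the vertices $u\in N_G(v)\cap W$ with $B(u)=B(v)-m(v)+a$.

By (K1) and (2) there are at most $2k$ blockers, and every blocker $u$ has $a\in B(u)$. Call $(v,a)$ *open* if no blocker has type $\mathsf H$ or $\mathsf R$. Pairs $(v,a)$ with $v\notin W$ count as both marked and open.

Call $v\in W$ *spoiled* in any of the following cases:

- it has type $\mathsf H$, and some $u\in N_F(v)$ of type $\mathsf H$ has $m(u)=m(v)$;
- it has type $\mathsf R$, and some $u\in N_G(v)\cap W$ of type $\mathsf R$ has $B(u)=B(v)$;
- it has type $\mathsf D$ and $1-p_v<\gamma^2$.

### 6.2. Options and their weights

For each $a\in C_1$ there are two kinds of options of color $a$.

- For each ordered pair $v,w$ with $\varphi(vw)=a$, there is an *arc* with tail $v$, head $w$ and slots $v^+,w^-$. It is *active* if $v$ has type $\mathsf O$ or $\mathsf R$, $w$ has type $\mathsf O$ or $\mathsf H$, $i(v)\ne i(w)$, both $(v,a)$ and $(w,a)$ are open, and $(w,a)$ is marked.
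- For each $v\in W$ with $a\in B(v)$ and $1-p_v\ge\gamma^2$, there is a *loop* with tail $v$ and the single slot $v^+$. It is *active* if $v$ has type $\mathsf D$ and $(v,a)$ is open and marked.

Options of the same color share no slot, and two slots lie together in at most one option. Join two options of color $a$ in $F_a$ if

1. their tails are adjacent in $F$; or
2. they are arcs whose heads both have type $\mathsf H$ and are adjacent in $F$; or
3. they are the two arcs on one edge.

Then $F_a$ has maximum degree at most $3q$. Let $b_o=1-\gamma$ for arcs and $b_o=1$ for loops, and put
$$x(o)=\frac{(1-\gamma^2)b_o}{n}\cdot\frac{\mathbf 1[o\text{ is active}]}{\Pr(o\text{ is active})}=\tilde O(1/q).$$

For $v\in W$, call $v^+$ *wanted* if $v$ has type $\mathsf O$ or $\mathsf R$, or is unspoiled of type $\mathsf D$. Call $v^-$ *wanted* if $v$ has type $\mathsf O$ or $\mathsf H$.

An edge $vw$ is *useful for* $v\in W$ if its color $a=\varphi(vw)$ lies in $C_0$, the vertex $w$ has type $\mathsf R$ and is not spoiled, and both $(v,a)$ and $(w,a)$ are open and marked.

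**Claim.** *The random choices can be made so that:*

- **(A1)** *$x(s)\le1$ for every slot, and $x(s)\ge1-2\gamma^2$ for every wanted slot;*
- **(A2)** *each $v\in W$ has at least $\ell=\lceil\gamma^{1.1}q\rceil$ useful edges $vw$ for each of the two values of $i(w)$;*
- **(A3)** *$\Lambda_x\le1+\sigma^3/2$ and $\Theta_x\le1/2-2\sigma$ in each $F_a$, and $\sum_{o\text{ of color }a}\omega(\mathrm{tail}(o))\,x(o)\le3$ for all $a$ and $\omega\in\Omega$;*
- **(A4)** *the spoiled vertices have weight at most $7k\gamma^2q$ for each $\omega\in\Omega$;*
- **(A5)** *each cluster has at most $4\tau q$ vertices not of type $\mathsf D$.*

*Proof.* Each individual requirement depends only on choices within bounded distance in $G$. By the Local Lemma, it suffices to show that each holds w.o.p.

Fix $v$. For each color $a$, let $w_a$ be the other end of the edge of color $a$ at $v$, if there is one. Consider the following data: the type and side of $w_a$, whether $w_a$ is a spoiled vertex of type $\mathsf R$, and whether $(v,a)$ and $(w_a,a)$ are open and marked. We claim that

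$$\text{each random choice affects these data for only }O(k)\text{ colors }a.\tag{4}$$

A sampling choice affects at most $2k+1$ marks. A given vertex $u$ equals $w_a$ for at most one $a$, and blocks $(v,a)$ for at most two $a$. If $u$ blocks $(w_a,a)$ with $a\ne m(u)$, then $|B(u)|\ge2$ and $|B(w_a)\triangle B(u)|\le2$. By (K2), this happens for at most $k$ colors. Finally, by (2), at most $k$ of the vertices $w_a\in W$ have $B(w_a)=B(u)$. This proves (4).

(A1) Condition on the type and side of $v$. The blockers relevant to an arc of color $a$ all miss $a$, so they differ from both its ends. Hence, if $v$ has type $\mathsf O$ or $\mathsf R$, each arc with tail $v$ has conditional expected weight $(1-\gamma^2)/(np_v)$. There are at most $np_v$ such arcs, and exactly that many if $v\in W$. The same holds for arcs with head $v$ when $v$ has type $\mathsf O$ or $\mathsf H$. If $v\in W$ is unspoiled of type $\mathsf D$, it has $n(1-p_v)$ loops, each of conditional expected weight $(1-\gamma^2)/(n(1-p_v))$.

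So $x(s)$ has conditional mean at most $1-\gamma^2$, with equality for wanted slots. Apply Lemma 3, using (4).

(A2) By (K4), at least $\sigma^4q/3$ edges at $v$ have colors in $C_0$. Suppose $(v,a)$ and $(w_a,a)$ clash. Their common outcome is $X+a$ for a nonempty set $X\in\{B(v),B(v)-m(v)\}$, and $|B(w_a)\triangle X|\le1$. Applying (K2) to $X+b$, for any fixed $b\notin X$, shows that this happens for at most $2k$ colors $a$.

Each remaining edge is useful and has a prescribed value of $i(w_a)$ with probability at least
$$\frac{\tau\gamma}{2}\cdot\frac{1-O(k\gamma)}{64k^2}.$$
Since $\gamma^{0.1}=\sigma^{10}$, the expected count is at least $2\ell$. Apply Lemma 3 to the count divided by $q$, using (4).

(A3) Define $\bar x$ in the same way as $x$, but omit openness from the definition of an active option. Openness is independent of the other conditions and has probability $1-O(k\gamma)$. Therefore
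$$x(o)\le(1+O(k\gamma))\bar x(o),\qquad\mathbb E\bar x(o)\le1/n,\qquad\mathbb E\big[\bar x(o)\mathbf 1[o\text{ has a head of type }\mathsf H]\big]\le\gamma/n.$$
Fix a color $a$. Each $\bar x(o)$ depends on $O(k)$ choices, and each choice affects $O(k)$ options of color $a$. In particular, each $\bar x(o)$ is independent of all but $O(k^2)$ of the others. Lemmas 3 and 7 give the following w.o.p., for each $\omega\in\Omega$ and each vertex $v$, where all options considered have color $a$.

- We have $\sum_o\omega(\mathrm{tail}(o))\bar x(o)\le\omega(V)/n+q^{-1/3}$.
- The sum of $\bar x(o)\bar x(o')$, over pairs whose tails form an edge of $F$ inside $N_F(v)$, is at most $(1/2-3\sigma)q^2/n^2+2q^{-1/3}$.
- The arcs with a head of type $\mathsf H$ and an end in $N_F(v)$ have total $\bar x$-weight $O(\gamma)$.

The first estimate gives the last assertion of (A3). Rules 2 and 3 in the definition of $F_a$ contribute $O(\gamma)+\tilde O(1/q)$ to each of $\Lambda_x$ and $\Theta_x$. Since $q/n=1+O(\sigma^4)$, we get $\Lambda_x\le1+O(\sigma^4)$ and $\Theta_x\le1/2-3\sigma+O(\sigma^4)$, as required.

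(A4) By (K1) and (2), a vertex is spoiled with probability at most $3k\gamma^2$. The type of $u$ matters only for vertices $v\in W$ with $m(v)=m(u)$ or $B(v)=B(u)$, and these have $\omega$-weight at most $2k$. Apply Lemma 3 to the spoiled weight divided by $q$.

(A5) By (Q2), every cluster vertex has $p_v\le3\tau$. Apply Chernoff's bound. ∎

### 6.3. Constructing the coloring

Fix choices as in the Claim, and apply Lemma 10 to the active options. For each $\omega\in\Omega$, use two weightings of the slots. The first puts weight $\omega(v)$ on each wanted slot of $v$, and the second puts weight $\omega(v)$ on $v^+$.

We obtain a set $M$. By (A1) and (R1), the wanted slots not covered by $M$ have $\omega$-weight at most $9\gamma^2q$. By (A3) and (R2), the tails of the options in any $M_a$ have $\omega$-weight at most $L^2$.

Make the following assignments.

- For each arc of $M$ with tail $v$, recolor its edge $\infty_{i(v)}$. This edge occupies the two slots of the arc.
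- For each option of $M$ with color $a$ and tail $v\in W$, put $f(v)=a$.
- For each unspoiled $v\in W$ of type $\mathsf H$, put $f(v)=m(v)$.

Next, change to $\mathsf O$ the type of every spoiled vertex, and of every vertex of $W$ of type $\mathsf D$ that has no loop in $M$. The words *open* and *useful* keep their original meanings.

A *demand* is an uncovered slot of a vertex $v\in W$ that is either $v^+$ with $v$ now of type $\mathsf O$ or $\mathsf R$, or $v^-$ with $v$ now of type $\mathsf O$ or $\mathsf H$. We call $v$ its *owner*. For each $\omega\in\Omega$, the demands, weighted by their owners, have total weight at most
$$2(7k+9)\gamma^2q\le\gamma^{1.5}q.\tag{5}$$

A *candidate* for a demand owned by $v$ is an edge $vw$, useful for $v$, such that $w^-$ stands for the same color $\infty_j$ as the demand. By (A2), each demand has at least $\ell$ candidates. The set $M$ uses neither the edge $vw$, whose color is in $C_0$, nor the slot $w^-$, since $w$ has type $\mathsf R$.

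Let candidates for different demands conflict if they use the same vertex $w$, or use the same edge, or have the same $\varphi$-color and owners adjacent in $F$. Apply (5) to $N_{G_0}(w)$ and $N_F(v)$. It shows that a candidate conflicts with at most $2\gamma^{1.5}q+2\le\ell/10$ others.

For each $\omega\in\Omega$ and $a\in C_0$, give each candidate of color $a$ the $\omega$-weight of its owner. By (5), the total weight is at most $\ell$. Lemma 4 now selects one candidate per demand, without conflicts, and with weight at most $2L^2$ in each of these weightings.

Recolor each selected edge $vw$ with the color for which its demand stands. This edge occupies the demand slot and $w^-$. If the demand is $v^+$, put $f(v)=\varphi(vw)$. This completes the definition of $\psi$ and $f$.

### 6.4. Verification

No slot is occupied twice. No edge is recolored twice, by rule 3 for $F_a$ and the definition of conflicts. So $\psi$ is proper. Every $v\in W$ has a color $f(v)$, which either lies in $B(v)$ or is the former color of a recolored edge at $v$. Hence no edge at $v$ has color $f(v)$.

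We next check that $f$ is proper on $F$. Adjacent vertices of type $\mathsf H$ have different colors because they are not spoiled. Every other $v\in W$ has $(v,f(v))$ open, so it differs in color from its $F$-neighbors of type $\mathsf H$. Colors assigned by $M$ lie in $C_1$ and are proper by rule 1. Colors assigned through demands lie in $C_0$ and are proper because the selected candidates do not conflict.

Property (P2) follows from $k+L^2+2L^2\le2k$. A cluster vertex of type $\mathsf D$ meets no recolored edge, so (A5) gives (P3).

It remains to compare color sets. The table lists all possibilities for $v\in W$. In its first row $a=f(v)$. In its second and third rows, $a$ is the former color of the edge occupying $v^-$. In all three rows, $(v,a)$ is marked and open.

| Final status of $v$ | Number of colors $\infty_j$ at $v$ | Colors of $C$ absent from the color set |
|---|---|---|
| $\mathsf D$ | 0 | $B(v)-a$ |
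| $\mathsf O$, or $\mathsf R$ with $v^-$ occupied | 2 | $B(v)+a$ |
| $\mathsf H$ | 1 | $B(v)-m(v)+a$ |
| $\mathsf R$ with $v^-$ unoccupied | 1 | $B(v)$ |

Suppose that $uv\in E(G[W])$ and that $u$ and $v$ have the same color set. They then see the same number of colors $\infty_j$.

If this number is 0 or 2, the common absent set has size at least 2. (In the first row, $|B(v)|\ge\gamma^2n$.) Two marked pairs would then clash, which is impossible.

If the number is 1, there are three cases.

- Both vertices have type $\mathsf R$. Then $B(u)=B(v)$, so both would have been spoiled.
- One vertex, say $v$, has type $\mathsf H$ and the other has type $\mathsf R$. Then $u$ is a blocker of $(v,a)$, contradicting openness.
- Both have type $\mathsf H$. Marked pairs do not clash, so the common absent set is a singleton $\{a\}$. The edges occupying $u^-$ and $v^-$ then both had color $a$. Rule 2 excludes this if $a\in C_1$, and the definition of conflicts excludes it if $a\in C_0$.

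This proves (P1), and with it Proposition 11. ∎

## 7. Proof of Theorem 1

Take $\psi$ and $f$ from Proposition 11. We color the cluster vertices, then the edges inside clusters, and finally the vertices of $S\setminus W$.

### 7.1. Vertices of clusters

Call $a\in C$ *forbidden* at $v\in Q$ if it appears on an edge of $G_0$ at $v$ or on a colored neighbor of $v$ outside $Q$. By (Q2), at most $4\tau q$ colors are ever forbidden at $v$. By (Q1), a cluster has at most $2\varepsilon q^2$ forbidden vertex–color pairs.

Fix $Q$ and $a$. Edges forbid $a$ at no more than $\eta q$ vertices of $Q$, by (K3). At most one vertex heavy for $Q$ has color $a$, since these vertices form a clique in $F$. It forbids $a$ at no more than $(1-\tau/2)\Delta$ vertices. By (P2) applied to $\omega_Q$, the other vertices of $W$ forbid $a$ at no more than $2k\eta\Delta=o(q)$ vertices. So $a$ is at present allowed at $(\tau/2-o(1))q$ or more vertices of $Q$.

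Partition $Q$ into at most $q$ *classes*, each a single vertex or a nonadjacent pair, using at most $\varepsilon q$ pairs. To see that this is possible, suppose $|Q|=q+t$ with $t>0$. The complement of $G[Q]$ has minimum degree at least $t$ and at least $2t$ vertices, so it has a matching of size $t$. We will give the classes of $Q$ distinct colors.

Call $a$ *special for $Q$* if it is at present forbidden at more than $\tau q$ vertices of $Q$. There are at most $2\varepsilon q/\tau$ such colors. The candidates for a special pair $(Q,a)$ are the vertices of $Q$ that form singleton classes, have at most $\eta q$ neighbors outside $Q$, and allow $a$. The first two conditions exclude only $o(q)$ vertices, so there are at least $\tau q/4$ candidates.

Let candidates for different pairs conflict if they are the same vertex, or if they are adjacent and are candidates for the same color. Each candidate has at most $2\varepsilon q/\tau+\eta q=o(q)$ conflicts. For each cluster $Q'$ and color $a$, give each candidate $v\notin Q'$ for color $a$ the weight $|N_G(v)\cap Q'|/(\eta q)\le1$. The total weight is at most $\varepsilon q/\eta$.

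By Lemma 4, we can assign each special color of each cluster to one of its candidates, without conflicts. Moreover, each color becomes newly forbidden at no more than $2L^2\eta q=o(q)$ vertices of any cluster. So a color that is not special for $Q$ is now forbidden at no more than $2\tau q$ vertices of $Q$.

Independently for each cluster, choose a uniformly random injection from its remaining classes to its non-special colors. There are at least $q/2$ such colors. We must avoid two kinds of bad events:

- a given class receives a given color that is forbidden at one of its vertices, which has probability at most $2/q$;
- two given classes in different clusters, joined by an edge, both receive a given color, which has probability at most $4/q^2$.

The bad events involving a fixed class have total probability at most $8\tau q\cdot2/q+4\tau q^2\cdot4/q^2=32\tau$. Those involving a fixed cluster–color pair have total probability at most $4\tau+4\varepsilon\le32\tau$.

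In the Lopsided Local Lemma for independent random permutations [7, 10], two bad events need be counted as dependent only if they share a class or a cluster–color pair. It suffices that the events dependent on any one bad event have total probability at most $1/4$. Here that total is at most $128\tau$. So all bad events can be avoided, and $f$ extends properly to the clusters.

### 7.2. Edges inside clusters

Treat the clusters one at a time. For $v\in Q$, let $U(v)$ consist of $f(v)$ and the colors of the edges of $G_0$ at $v$. By (K3) and (P3), each color of $C^*$ lies in $U(v)$ for at most $5\tau q$ vertices $v\in Q$.

Let $t_v=\Delta+2-d_G(v)\ge2$. Then
$$|U(v)|+t_v=\Delta+3-d_{G[Q]}(v)\le3\tau q.\tag{6}$$
We first choose the set $T(v)\subseteq C^*\setminus U(v)$, of size $t_v$, of colors that will be absent at $v$. We require:

- **(T1)** $T(v)$ differs from the absent set of each neighbor in $W$, in $Q$, or in an earlier cluster;
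- **(T2)** each color lies in at most $101\tau q$ of the sets $T(v)$, $v\in Q$;
- **(T3)** for each color $c$, the number of $v\in Q$ with $c\notin U(v)\cup T(v)$ is even.

We build these sets gradually. Call a color *full* if it lies in at least $100\tau q$ of the current sets. By (6), at most $q/25$ colors are ever full. A full color will be added to at most two further sets, which ensures (T2).

Begin by putting $t_v-2$ non-full colors from outside $U(v)$ into each $T(v)$. To *finish* $v$ is to add its last two colors. Call a color *odd* if (T3) currently fails for it. The number of odd colors is even, by (6) and the handshake lemma in $G[Q]$.

While more than $q/10$ colors are odd, take an unfinished vertex $v$ and finish it with two odd, non-full colors outside $U(v)\cup T(v)$. At least $q/20$ such colors are available. Each neighbor whose absent set is already determined excludes at most one pair of them, so we can respect (T1). Each step removes two odd colors, so this phase finishes at most $(\Delta+3)/2$ vertices.

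Pair up the remaining odd colors. If there are none, use the single pair $(a,a)$ for an arbitrary color $a$. For each pair $(a,b)$ in turn, take unfinished vertices $v_1,\dots,v_j$. Use $j=3$ for every pair except the last, which takes all remaining vertices. At least $q/4$ vertices are unfinished whenever we start a pair. We may therefore arrange that
$$a\notin U(v_1)\cup T(v_1),\qquad b\notin U(v_i)\cup T(v_i)\quad\text{for }i=j-1,j.$$
Finish $v_1,\dots,v_j$ with the respective pairs
$$\{a,c_1\},\ \{c_1,c_2\},\ \dots,\ \{c_{j-1},b\}.$$
Choose the $c_i$ in order. Each $c_i$ must be non-full, different from $a$ and $b$, and outside the current sets $U\cup T$ at $v_i$ and $v_{i+1}$.

Condition (T1) excludes only $O(\tau q)$ further values of $c_i$. Indeed, $T(v_i)$ contains $c_{i-1}$, where $c_0=a$. So it can coincide only with one of the at most $101\tau q$ sets in $Q$ that contain this color, or with the absent set of one of at most $2\tau q$ neighbors outside $Q$. Each of these sets excludes at most one value. When choosing $c_{j-1}$, the same count applies to $T(v_j)$, which contains $b$. Also $T(v_{j-1})\ne T(v_j)$, since only the latter contains $b$.

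So all the choices can be made. Each $c_i$ is added twice, and hence (T3) holds at the end.

Now form a graph $J$ on $Q\sqcup C^*$ from $G[Q]$ by joining $v$ to $c$ whenever $c\notin U(v)\cup T(v)$. By (6), each $v\in Q$ has equally many neighbors in $Q$ and in $C^*$. By (T3), each color has even degree. The numbers of non-neighbors that occur in Theorem 5 are $O(\tau q)$, which is at most $\tau_0q$ since $\tau$ is small.

Theorem 5 therefore decomposes $J$ into triangles $uvc$ with $u,v\in Q$ and $c\in C^*$. For each such triangle, give the edge $uv$ the color $c$. Every color outside $U(v)\cup T(v)$ then appears on exactly one edge of $G[Q]$ at $v$, and no other color appears on these edges. The coloring is proper, and the set of colors absent at $v$ is exactly $T(v)$.

### 7.3. The remaining vertices

All edges are now colored. By (P1) and (T1), adjacent colored vertices have different color sets. The uncolored vertices are those of $S\setminus W$, and they have degree at most $\Delta/2$. We color them one at a time, using the counting argument of [3, Lemma 1].

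Let $E_v$ be the set of colors on the edges at such a vertex $v$. We must avoid $E_v$. For each colored neighbor $u$, we must also avoid the color of $u$, and any color $c\notin E_v$ for which $E_v+c$ is the color set of $u$. If such a $c$ exists, the color of $u$ lies in $E_v+c$. So each neighbor excludes at most one color outside $E_v$.

At most $2d(v)\le\Delta$ colors are excluded, so a color remains for $v$. The result is an AVD total coloring of $G$ with the $\Delta+3$ colors of $C^*$. This proves Theorem 1, and Corollary 2 follows because $\chi''(G)\le\chi''_a(G)$. ∎

## References

1. *Asymptotically optimal weighted edge colorings via local bin packing*, arXiv:2611.03190 (2026).
2. P. N. Balister, A. Kostochka, H. Li and R. H. Schelp, Balanced edge colorings, *J. Combin. Theory Ser. B* 90 (2004).
3. D. Behera, M. C. Francis and S. K. Pallathumadam, Adjacent vertex distinguishing total coloring of 3-degenerate graphs, arXiv:2508.03549 (2025).
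4. M. Behzad, *Graphs and Their Chromatic Numbers*, Ph.D. thesis, Michigan State University, 1965.
5. G. Chen, F. Folz and S. Shan, A proof of the Conformability Conjecture, arXiv:2612.08238 (2026).
6. T. Coker and K. Johannson, The adjacent vertex distinguishing total chromatic number, *Discrete Math.* 312 (2012).
7. P. Erdős and J. Spencer, Lopsided Lovász Local Lemma and Latin transversals, *Discrete Appl. Math.* 30 (1991).
8. H. Finner, A generalization of Hölder's inequality and some probability inequalities, *Ann. Probab.* 20 (1992).
9. D. Gavinsky, S. Lovett, M. Saks and S. Srinivasan, A tail bound for read-$k$ families of functions, *Random Structures Algorithms* 47 (2015).
10. D. G. Harris and A. Srinivasan, A constructive Lovász Local Lemma for permutations, *Theory Comput.* 13 (2017).
11. H. Hatami, $\Delta+300$ is a bound on the adjacent vertex distinguishing edge chromatic number, *J. Combin. Theory Ser. B* 95 (2005).
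12. P. E. Haxell, A note on vertex list colouring, *Combin. Probab. Comput.* 10 (2001).
13. P. Keevash, Coloured and directed designs, in *Building Bridges II*, Springer, 2019; arXiv:1807.05770 (whose numbering we use).
14. P. Keevash, The existence of designs II, arXiv:1802.05900 (2018).
15. Y. Lu, J. Li, R. Luo and Z. Miao, Adjacent vertex distinguishing total coloring of graphs with maximum degree 4, *Discrete Math.* 340 (2017).
16. Z. Miao, R. Shi, X. Hu and R. Luo, Adjacent vertex distinguishing total colorings of 2-degenerate graphs, *Discrete Math.* 339 (2016).
17. M. Molloy and B. Reed, A bound on the total chromatic number, *Combinatorica* 18 (1998).
18. M. Molloy and B. Reed, *Graph Colouring and the Probabilistic Method*, Springer, 2002.
19. B. Morris, Improved mixing time bounds for the Thorp shuffle and $L$-reversal chain, *Ann. Probab.* 37 (2009).
20. B. Reed, $\omega$, $\Delta$, and $\chi$, *J. Graph Theory* 27 (1998).
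21. V. G. Vizing, Some unsolved problems in graph theory, *Russian Math. Surveys* 23 (1968).
22. Z. Zhang, X. Chen, J. Li, B. Yao, X. Lu and J. Wang, On adjacent-vertex-distinguishing total coloring of graphs, *Sci. China Ser. A* 48 (2005).
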